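# The approximation threshold of fully dynamic submodular maximization over matroids, to within 0.001

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider maximizing a monotone submodular function under a matroid constraint during $n$ insertions and deletions. The best ratio achievable with $\mathrm{polylog}(n)$ amortized oracle queries was known only to lie between $1/4$ and $1/2$. We show that it lies between $0.3178$ and $0.3186$. Our algorithm works for every matroid. Our lower bound is polynomial in $n$ and holds for partition matroids of polylogarithmic rank. Matroid constraints are therefore strictly harder than a cardinality constraint, whose threshold is $1/2$. The main tools are a nearly linear form of swap rounding and a theorem that turns streaming lower bounds into dynamic query lower bounds.

## 1. Introduction

Let $f$ be a monotone submodular function with $f(\emptyset)=0$, given by a value oracle. A matroid of rank $k$ is given by an independence oracle. An oblivious adversary makes $n$ insertions and deletions, and $n$ is known. After each update the algorithm outputs an independent set of present elements, which is compared with the current optimum $\mathrm{OPT}$. The cost is the amortized number of oracle queries.

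**Previous results.** For a cardinality constraint, ratio $1/2-\varepsilon$ is achievable with polylogarithmic cost [LMN+20]; see also [Mon20]. Chen and Peng [CP22] proved that $1/2+\varepsilon$ requires cost $n^{\Omega(1)}$, and asked what is possible for matroids.

For matroids, ratio $1/4-\varepsilon$ was obtained with cost $\mathrm{poly}(k,\log n)$ in [DFL+23, BBG+24], and recently with polylogarithmic cost in [BGH+26]. To my knowledge, no better ratio and no hardness below $1/2$ were known.

More is known about single-pass streaming without deletions. Put
$$\rho=\max_{\alpha>0}\frac{1-e^{-\alpha}}{1+\alpha}=0.31784\ldots,$$
attained at $\alpha=1.146\ldots$. Feldman et al. [FLN+22] achieve $\rho-\varepsilon$ with memory $\tilde O(k)$; the constant appeared earlier in [CHJ+17]. Hajiaghayi, Mittal and Monemizadeh [HMM26] show that $0.31857$ is impossible with that memory. This does not by itself restrict a dynamic algorithm, which has unlimited memory and can revisit old elements.

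**New results.**

**Theorem 1.** For every fixed $\varepsilon>0$ there is a randomized fully dynamic algorithm for arbitrary matroids that makes $O_\varepsilon(\log^6 n)$ expected amortized value and independence queries. With probability at least $1-1/n$, its output is a $(\rho-\varepsilon)$-approximation at all times. It queries only elements that are currently present.

**Theorem 2.** For every $\gamma>0.31857$ there is $c>0$ such that the following holds for infinitely many $n$. For every randomized algorithm with at most $n^c$ expected amortized value queries, there are an instance and a time at which its output has value below $\gamma\,\mathrm{OPT}$ with probability $1-o(1)$. The constraint is a known partition matroid of rank $\log^{O(1)}n$. The algorithm may query all elements inserted so far, including deleted ones.

The rank in Theorem 2 is polylogarithmic. So the threshold lies in $[0.3178,\,0.3186]$ whether "efficient" means $\mathrm{polylog}(n)$, $\mathrm{poly}(k,\log n)$, or $\mathrm{poly}(k)\,n^{o(1)}$.

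For $\gamma\ge0.3317$, the proof of Theorem 2 is self-contained. The constant $0.31857$ uses the computer-assisted theorem of [HMM26] as a black box. I do not close the remaining gap of $0.00073$. The authors of [HMM26] conjecture that $\rho$ is the streaming threshold. By our reduction, a proof of this for their class of instances would make Theorem 1 exactly optimal.

**Standard facts.** Write $f(u\mid S)=f(S+u)-f(S)$.

* **(F1)** The multilinear extension $G$ of a nonnegative monotone submodular function has nonnegative first and nonpositive second partial derivatives. Also $G(cx)\ge cG(x)$ for $c\in[0,1]$.
* **(F2)** If a random set $O'\subseteq O$ contains each element with probability at least $p$, then $\mathbb E f(O')\ge pf(O)$.
* **(F3)** If an ordered set contains exactly one circuit, binary search for the shortest dependent prefix finds the last element of that circuit [CLS+19, Ngu19].

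Notation introduced inside a section is local to it.

## 2. Swap rounding with nearly linearly many queries

Swap rounding [CVZ10] uses a number of independence queries quadratic in the rank. Kobayashi and Terao [KT24] reduced the exponent to $3/2$ by finding cycles in an exchange graph. Terao's nearly linear offline algorithm [Ter26] avoids rounding. We need rounding that does not look at the objective, and we obtain it by replacing the cycle with a walk of geometric length.

**Lemma 3.** Let $I_1,\dots,I_m$ be independent sets of size at most $s$, where $m\ge2$ is a power of two, and let $x=\frac1m\sum_r\mathbf 1_{I_r}$. With $O(ms\,\varepsilon^{-1}\log m\log(2s))$ expected independence queries, one can sample an independent set $S\subseteq\bigcup_r I_r$ such that
$$\mathbb E\,g(S)\ge G((1-\varepsilon)x)$$
for every nonnegative monotone submodular $g$ with multilinear extension $G$.

*Proof.* Add free dummy elements of value zero and truncate to rank $s$, so that all sets become bases. Put $\theta=1-\varepsilon/\log_2m$ and $q=\theta/(2-\theta)$.

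We first merge two bases $B_1,B_2$. For $v\in B_1\triangle B_2$, let $B(v)$ be the one not containing $v$. The set $v+(B_1\cap B_2)$ is independent. So (F3) finds $v'\in B(v)\setminus(B_1\cap B_2)$ such that $B(v)+v-v'$ is a base.

Choose any $v_0\in B_1\triangle B_2$ and define $v_{i+1}=v_i'$; repetitions are allowed. Draw $i\ge0$ with probability $(1-q)q^i$, and replace $B(v_i)$ by $B(v_i)+v_i-v_{i+1}$. Now $v_i$ lies in both bases and $v_{i+1}$ in neither. Repeat until both bases equal some $B$. There are at most $s$ steps, each using $1/(1-q)\le\varepsilon^{-1}\log_2m$ searches in expectation.

Let $\beta>0$, and let $y$ have coordinates in $[0,1-2\beta]$. Consider
$$z=y+2\beta\mathbf 1_{B_1\cap B_2}+\theta\beta\mathbf 1_{B_1\triangle B_2}.$$
A step raises one coordinate and lowers another. By multilinearity and (F1), the new vector satisfies $G(z')\ge G(z)+\langle\nabla G(z),z'-z\rangle$. The expected change telescopes:
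$$\mathbb E[z'-z]=\beta(1-q)\sum_{i\ge0}q^i\big((2-\theta)\mathbf 1_{v_i}-\theta\mathbf 1_{v_{i+1}}\big)=\beta(1-q)(2-\theta)\mathbf 1_{v_0}\ge0 .$$
So $G(z)$ is a submartingale, and
$$\mathbb E\,G(y+2\beta\mathbf 1_B)\ge G\big(y+\theta\beta(\mathbf 1_{B_1}+\mathbf 1_{B_2})\big).$$

Merge the $m$ bases along a complete binary tree, giving a base at depth $j$ the weight $(\theta/2)^j$. Apply the last inequality at each merge. The root has weight $1$ and each leaf has weight at least $(1-\varepsilon)/m$. ∎

The lemma also applies to $g(\cdot\cup Y)$ for fixed $Y$. Hence its conclusion holds for the union of independent runs on disjoint supports, with $x$ the sum of their vectors.

## 3. The algorithm

The geometric thresholds and scaled masses below come from [FLN+22]. Levels with random choices follow [LMN+20, Mon20]. We must also estimate marginals from few samples and keep the solution integral.

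Assume that $\varepsilon=1/m$ for a large power of two $m$, and that $n$ is large in terms of $m$. Discard loops, and treat a reinserted element as new.

For every $v=2^j$ with $j\in\mathbb Z$, run a copy of the algorithm on the elements with $f(\{u\})\in[\varepsilon v/n,v]$. An update affects $O(\log n)$ copies. Report the output of the copy for which the largest present singleton value lies in $(v/2,v]$. The ignored elements are worth at most $\varepsilon v\le2\varepsilon\,\mathrm{OPT}$.

After scaling to $v=1$, it suffices to give one copy with cost $O_\varepsilon(\log^4n)$ whose output at each fixed time has expected value at least
$$(\rho-O(\varepsilon))\,\mathrm{OPT}-O(\varepsilon).\tag{1}$$
Indeed, no output exceeds $\mathrm{OPT}$, so the reported set is then a $(\rho-O(\varepsilon))$-approximation with probability at least $\varepsilon$. Taking the best of $O(\varepsilon^{-1}\log n)$ independent repetitions and rescaling $\varepsilon$ gives Theorem 1.

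### 3.1 Description

Let $\alpha$ be the maximizer in the definition of $\rho$. Put $\tau_i=(\varepsilon/n)e^{\alpha i/m}$ for $0\le i\le I$, where $I$ is the first index with $\tau_I>1$. Set
$$\delta=4^{-m}/2,\quad K=m^2/\delta,\quad \Gamma=\lceil m\ln K\rceil,\quad C=3(I+1)m\,e^{\alpha\Gamma},\quad s=\lceil10\log_2n\rceil .$$

**Entries.** The algorithm keeps a list $E$ of *entries*. An entry $e$ has an element $u_e$, an index $i$, a threshold $\tau_e=\tau_i$, and a number $w_e\ge\tau_e$. Its *mass* is $a_e=\tau_e/(mw_e)\le\varepsilon$. It is *live* until $u_e$ is deleted, and *dead* afterwards. Entries with the same element are treated as parallel in the matroid.

For a set $X$ of entries, form a random set $R(X)$ by including $u_e$ with probability $1-e^{-a_e}$, independently for each $e\in X$.

**Testing a pair $(u,i)$.** Let $E^\circ$ be the live entries, and let
$$\varphi(z)=\mathbb E\min\{f(u\mid R(E^\circ)),\,z/\delta\}.$$
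Compute an empirical mean $\hat\varphi$ from $O_\varepsilon(\log n)$ fresh samples. By Hoeffding's inequality, with probability at least $1-n^{-10}$ the test is *accurate*, meaning $|\hat\varphi(\tau_j)-\varphi(\tau_j)|\le\varepsilon\tau_j$ for all $j$.

Let $w$ be the largest $\tau_j$ with $\hat\varphi(\tau_j)\ge\tau_j$, or $0$ if there is none. Note that $w\le1<\tau_I$. The pair *passes* if $w\ge\tau_i$ and $u$ together with the live entries of index $i$ is independent.

**Windows.** Cut the indices into consecutive blocks of length $\Gamma$. Declare every $m$-th block a *gap*, using a uniformly random offset. The maximal runs of indices outside the gaps are the *windows*. Each index lies in a gap with probability $\varepsilon$.

**Levels.** There are levels $j=0,\dots,\lfloor\log_2n\rfloor+1$. Each stores a list $E$, candidate sets $U_0,\dots,U_I$, a set of *closed* windows, and an independent set $T$ of entries. All are initially empty. Put $N_0=0$, and $N_j=K2^j$ for $j\ge1$.

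After update $t$, recompute every level $j$ with $2^j\mid t$, from highest to lowest, as follows.

1. Copy level $j+1$. Add to every $U_i$ the elements inserted since level $j+1$ was computed. Remove deleted elements from the $U_i$, and dead entries from $T$.
2. For each $i$, perform *rounds* while $|U_i|>N_j$. A round tests $s$ independent uniform elements of $U_i$ with index $i$. If a test fails, remove one failing element from $U_i$. Otherwise remove the last tested element from $U_i$ and append it to $E$, with index $i$ and the number $w$ from its test.
3. Close every unclosed window $W$ that has more than $CN_j$ entries, as follows.
   * For each residue $r$ modulo $m$, scan the live entries of $W$ with index $\equiv r$ in decreasing order of index. Greedily choose an independent set $I_{W,r}$.
   * Round these $m$ sets to one set $S_W$ by Lemma 3.
   * Insert the entries of $S_W$ into $T$ one at a time. Whenever a circuit forms, use (F3) to evict an entry of the circuit from the lowest window it meets.

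The output is the set of elements of $T$ at level $0$.

**Cost.** After step 1 we have $|U_i|\le3K2^j$. So step 2 has at most $3K(I+1)2^j$ rounds and costs $O_\varepsilon(2^j\log^3n)$.

A window closed in step 3 had at most $CN_{j+1}$ entries at level $j+1$, so it now has $O_\varepsilon(2^j\log n)$. There are $O_\varepsilon(\log n)$ windows, so step 3 also costs $O_\varepsilon(2^j\log^3n)$ in expectation.

Level $j$ is recomputed once every $2^j$ updates. The amortized cost is therefore $O_\varepsilon(\log^4n)$.

### 3.2 Approximation

Fix a time $t$. Consider the computations that produced the current levels, and the list $E$ at level $0$. This list is independent of the window offset and of the rounding.

Let $A_i$ be the set of entries of index $i$, including dead ones. Put
$$Z=\frac1m\sum_i\tau_i|A_i|=\sum_{e\in E}a_ew_e .$$
Let $Z_{\rm dead}$ and $Z_{\rm gap}$ be the contributions of dead entries and of entries in gaps.

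These computations contain at most $n(I+1)$ rounds. So all their tests are accurate with probability at least $1-n^{-8}$. Since $Z$ and $\mathrm{OPT}$ are $O(n)$, inaccurate tests affect the expectations below by $o(1)$.

**Lemma 4.** If all tests are accurate, then $\mathrm{OPT}\le(1+\alpha+O(\varepsilon))Z+O(\varepsilon)$.

*Proof.* Let $R=R(E)$, and define $R^+$ in the same way with masses $(1+\varepsilon)a_e$. For every decreasing event $\mathcal D$,
$$\Pr[R^+\in\mathcal D]\le\Pr[R\in\mathcal D]^{1+\varepsilon}.\tag{2}$$
The same holds for any prefix of $E$. This is a version of [Gri99, Theorem 2.38]. It follows by induction on the number of entries from
$$p^\kappa x^\kappa+(1-p^\kappa)y^\kappa\le(px+(1-p)y)^\kappa\qquad(x\ge y\ge0,\ \kappa=1+\varepsilon,\ p=e^{-a_e}).$$
This inequality is an equality at $x=y$, and its right side has the larger derivative in $x$.

*Bounding $\mathbb Ef(R)$.* Let $h_e=f(u_e\mid R_{<e})$, where $R_{<e}$ uses only the entries before $e$. Let $w'_e=e^{\alpha/m}w_e$ be the next threshold after $w_e$. By maximality of $w_e$ and submodularity,
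$$\mathbb E\min\{h_e,w'_e/\delta\}\le(1+\varepsilon)w'_e .$$
Hence $\Pr[h_e>z]\le2\delta$ for $z\ge w'_e/\delta$. By (2), passing to $R^+$ multiplies each such tail probability by at most $(2\delta)^\varepsilon=1/4$.

Write $\mathbb Ef(R)=\sum_e(1-e^{-a_e})\,\mathbb Eh_e=P+H$, where $P$ collects the terms $\min\{h_e,w_e'/\delta\}$ and $H$ collects the excess. Then $P\le(1+O(\varepsilon))Z$, and
$$P+H\le\mathbb Ef(R^+)\le(1+\varepsilon)(P+H/4).$$
Thus $H\le2\varepsilon P$, and $\mathbb Ef(R)\le(1+O(\varepsilon))Z$.

*Bounding the optimum.* Let $O$ be optimal. Each $o\in O$ was removed from each $U_i$ in some round. Let $i(o)$ be the least $i$ for which this happened with $w<\tau_i$; the index $I$ always qualifies.

For $i<i(o)$, the element $o$ is spanned by $A_i$. So at most $|A_i|$ elements of $O$ have $i(o)>i$, and
$$\sum_{o\in O}\tau_{i(o)}\le n\tau_0+\sum_{i<I}(\tau_{i+1}-\tau_i)|A_i|\le\varepsilon+(\alpha+O(\varepsilon))Z .$$
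The failed test gives $\mathbb E\min\{f(o\mid R),\tau_{i(o)}/\delta\}\le(1+\varepsilon)\tau_{i(o)}$. Therefore the set $O'=\{o\in O:f(o\mid R)\le\tau_{i(o)}/\delta\}$ contains each $o$ with probability at least $1-2\delta$. By (F2) and submodularity,
$$(1-2\delta)f(O)\le\mathbb Ef(O')\le\mathbb Ef(R)+(1+\varepsilon)\sum_o\tau_{i(o)} .\qquad∎$$

**Lemma 5.** $\mathbb EZ_{\rm dead}\le(2/K)\,\mathbb EZ+o(1)$.

*Proof.* Entries created at level $0$ are live. In a round at level $j\ge1$ we have $|U_i|>K2^j$, and fewer than $2^j$ of these elements are deleted by time $t$. The deletions are fixed in advance.

Condition on the past, and let $p$ be the probability that one draw passes. The round creates an entry with probability $p^s$. It creates an entry that dies by time $t$ with probability at most $p^{s-1}/K\le(2p^s+2^{1-s})/K$. Multiply by $\tau_i/m$ and sum over the rounds. ∎

**Lemma 6.** The output has expected value at least $(1-e^{-\alpha}-O(\varepsilon))\,\mathbb EZ-o(1)$.

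*Proof.* Regard $f$ as a function on sets of entries, and define
$$\tilde f(X)=\min_{Y\subseteq X}\Big(f(Y)+\sum_{e\in X\setminus Y}w_e/\delta\Big),\qquad g(X)=\mathbb E\,\tilde f(X\cap D).$$
Here $D$ contains each entry independently with probability $m(1-e^{-a_e})\le\tau_e/w_e$.

The convolution of a monotone submodular function with a nonnegative modular function is monotone submodular. So $g$ is monotone submodular, $g\le f$, and every marginal of $e$ in $g$ is at most $\tau_e/\delta$. Submodularity also gives
$$\tilde f(X)\ge\sum_{e\in X}\min\{f(e\mid X_{<e}),\,w_e/\delta\}.\tag{3}$$

*The rounded sets.* Assume all tests are accurate. Let $X$ be the set of entries in $\bigcup_{W,r} I_{W,r}$ that are live at time $t$. All of $X_{<e}$ was live when $e$ was tested, and that test gave $\varphi(w_e)\ge(1-\varepsilon)w_e$. By Lemma 3, (F1) and (3), the expectation over the rounding satisfies
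$$\mathbb E\,g\Big(\bigcup_WS_W\Big)\ge(1-\varepsilon)G(\mathbf 1_X/m)\ge(1-\varepsilon)^2\sum_{e\in X}(1-e^{-a_e})w_e\ge\frac{1-3\varepsilon}m\sum_{e\in X}\tau_e .$$

Every nonempty window is closed by level $0$. For $i\in W$, let $A_i'\subseteq A_i$ be the entries that existed and were live when $W$ was closed. This set is independent. So for $r\equiv i$, the greedy set $I_{W,r}$ has at least $|A_i'|$ entries of index at least $i$. Since $\tau_{i'}\ge(1-e^{-\alpha})\sum_{i\le i',\,i\equiv i'}\tau_i$, we obtain
$$\sum_r\sum_{e\in I_{W,r}}\tau_e\ge(1-e^{-\alpha})\sum_{i\in W}\tau_i|A_i'|.$$

Suppose $W$ was closed at level $j\ge1$. It then had more than $CK2^j$ entries, and lower levels add at most $3K(I+1)2^j$. Thresholds in $W$ differ by a factor of at most $e^{\alpha\Gamma}$. So the later entries carry at most an $\varepsilon$ fraction of the total threshold in $W$. Altogether,
$$\frac1m\sum_{e\in X}\tau_e\ge(1-e^{-\alpha}-\varepsilon)Z-Z_{\rm gap}-2Z_{\rm dead},\qquad \mathbb EZ_{\rm gap}=\varepsilon\,\mathbb EZ .$$

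*Passing to $T$.* An entry of $\bigcup_W S_W$ that is missing from $T$ is dead or was evicted. Removing the dead entries lowers $g$ by at most $mZ_{\rm dead}/\delta$. By Lemma 5, this has expectation at most $2\varepsilon\,\mathbb EZ+o(1)$.

Let $S_{>W}$ be the union of the rounded sets of the windows above $W$. By reverse induction on eviction time, every evicted entry of $S_W$ is spanned by $S_{>W}$ together with the entries of $S_W$ that are never evicted. Since $S_W$ is independent, at most $|S_{>W}|$ of its entries are evicted.

Because of the gaps, the top thresholds of all windows below that of an entry $e$ sum to at most $2\tau_e/K$. So evictions lower $g$ by at most $2mZ/(K\delta)=2\varepsilon Z$. Finally, $f(T)\ge g(T)$. ∎

Lemmas 4 and 6 give (1). This proves Theorem 1.

## 4. Coverage games

The lower bound goes through a finite object that involves no oracles and no memory bounds.

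**Definition.** A *game* has a uniformly random *scenario* $\xi\in\mathbb Z_q^L$, a finite set $J$ of parts, and a finite set $\Omega$ of items with weights $w_\omega\ge0$. For each step $t\in[L]$ it has rates $g_{t,j,\omega}(\xi_{<t})\ge0$. It also has nonnegative functions $z_{t,j}(\xi)$ and $y_{t,\omega}(\xi)$ satisfying
$$\sum_tz_{t,j}\le1,\qquad\sum_ty_{t,\omega}\le1,\qquad\mathbb E[y_{t,\omega}\mid\xi_{<t}]\le\sum_jg_{t,j,\omega}\,\mathbb E[z_{t,j}\mid\xi_{<t}].\tag{4}$$
Its two values are
$$\mathrm{opt}=\mathbb E\sum_{t,\omega}w_\omega y_{t,\omega},\qquad\mathrm{alg}=\mathbb E\max_x\sum_\omega w_\omega\Big(1-e^{-\sum_{t,j}g_{t,j,\omega}x_{t,j}}\Big).$$
The maximum is over $x\ge0$ with $\sum_tx_{t,j}\le1$ for every $j$.

The planted solution spends capacity $z$ and obtains coverage $y$, and these need to balance only in conditional expectation. The solution $x$ must pay for its coverage in each scenario separately.

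Any finite random process with rational transition probabilities can be generated by uniform symbols, so we may describe games by such processes.

**Theorem 7 (lifting).** If some game has $\mathrm{alg}<\gamma\cdot\mathrm{opt}$, then the conclusion of Theorem 2 holds for $\gamma$.

Section 5 proves this theorem. The next two propositions supply the games, and so complete the proof of Theorem 2.

### 4.1 An explicit game

**Proposition 8.** Some game has $\mathrm{alg}<0.3317\,\mathrm{opt}$.

*Proof.* There is one part, and there are $T$ phases of $R$ steps each. Each phase is a stationary form of the $1/2$-hardness construction of [FNSZ20]. After each phase the process stops with rational probability $\delta$. Let $D\le T$ be the last phase played, and put $W_i=(1-\delta)^{1-i}$. Then $W_i\Pr[D\ge i]=1$.

Let $\theta=1/b$ for an integer $b$. Step $(i,s)$ draws a uniform symbol $\xi_{i,s}\in\mathbb Z_b$. A *slot* $\sigma\in\mathbb Z_b^R$ *fires* at this step if $\sigma_s=\xi_{i,s}$.

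The items are triples $(i,\sigma,r)$ with $0\le r<R$, of weight $W_i/(\theta Rb^R)$. Such an item is *open* at step $(i,s)$ if $i\le D$ and $\sigma$ has fired exactly $r$ times earlier in phase $i$. Open items have rate $\theta R/\delta$, and all others have rate $0$. Let $y=1$ when the item is open and its slot fires, and $y=0$ otherwise. Let $z_{(i,s)}=\mathbf 1[D=i]/R$. Then (4) holds and $\mathrm{opt}=T$.

Suppose $x$ spends $\delta\lambda_i$ in phase $i\le D$. Each item is open during an interval of steps. Set aside each slot's first item and its final unfinished item; these are worth at most $2W_i/(\theta R)$ in total. Among the other items, a given interval of length $\ell$ occurs in at most a $\theta^2(1-\theta)^{\ell-1}$ fraction of the slots, in every scenario.

There are at most $R$ intervals of length $\ell$, and their exponents sum to at most $R\theta\ell\lambda_i$. By Jensen's inequality, phase $i$ is worth at most
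$$W_i\Big(\sum_{\ell\ge1}\theta(1-\theta)^{\ell-1}(1-e^{-\theta\ell\lambda_i})+\frac2{\theta R}\Big)=W_i\Big(\frac{\lambda_i}{1+\lambda_i}+o(1)\Big).$$
The error is uniform in $\lambda_i$ as $\theta\to0$ and $\theta R\to\infty$.

Apply the inequality $W\lambda/(1+\lambda)\le(\sqrt W-\sqrt p)_+^2+p\lambda$ with $p=c^2W_D$ and $c=0.424$. We have $\sum_i\lambda_i\le1/\delta$ and $\mathbb EW_D\le\delta T+1$. Therefore
$$\mathrm{alg}\le\Big(T+\frac1\delta\Big)\Big(\int_0^\infty(e^{-h/2}-c)_+^2\,dh+c^2+\delta\Big)+o(T).$$
The integral plus $c^2$ equals $(1-2c)^2+2c^2\ln(1/c)<0.33162$. Take $\delta$ small and then $T$ large. ∎

### 4.2 Games from streaming lower bounds

In the streaming model of [HMM26], elements come from a catalogue on which the objective and the partition are known in advance. Only memory between arrivals is charged, and a stored element takes a word of $O(\log n)$ bits. Computation is free, and a randomized algorithm is a distribution over deterministic ones.

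**Theorem ([HMM26, Theorem 1.1]).** Every randomized single-pass algorithm with $k\,\mathrm{polylog}(n)$ bits of memory has instances of arbitrarily large rank $k$ on which $\mathbb Ef(S)<0.31857\,\mathrm{OPT}$. This holds for unweighted coverage functions with $O(k\log k)$ features, under a partition matroid with unit capacities.

**Proposition 9.** For every $\gamma>0.31857$, some game has $\mathrm{alg}<\gamma\cdot\mathrm{opt}$.

*Proof.* Suppose every game has $\mathrm{alg}\ge\gamma\cdot\mathrm{opt}$. We construct a streaming algorithm of ratio $\gamma-O(\varepsilon)$, contradicting the cited theorem.

*A backward construction.* Let $p_t\ge0$ be adapted to a finite filtration $(\mathcal F_t)$, with $\mathbb E[\sum_{s\ge t}p_s\mid\mathcal F_t]\le1$ for all $t$. Define, backwards in $t$ and with $0/0=0$,
$$z_t=p_t\,\frac{1-\sum_{s>t}z_s}{1-\mathbb E[\sum_{s>t}p_s\mid\mathcal F_t]}.\tag{5}$$
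The denominator is at least $p_t$. By induction, $z_t\ge0$, $\sum_tz_t\le1$, and $\mathbb E[z_t\mid\mathcal F_t]=p_t$.

*The algorithm for a known distribution.* Fix the catalogue, $n$, $k$, and a power of two $v$. Consider any rational distribution on streams of rank at most $k$ with optimum in $[v,2v)$. Fix an optimal set $O$ for each stream.

Process each arrival $e$ in $H=\lceil1/\varepsilon\rceil$ steps. At step $t$, record $M_t=e$ with probability $\Pr[e\in O\mid M_{<t},e]$, and otherwise put $M_t=\bot$. At the end, output the best independent set of recorded elements.

Let $o_t=e$ if $e\in O$, and $o_t=\bot$ otherwise. Given $M_{<t}$, the variables $M_t$ and $o_t$ have the same law.

*The game.* The information available at step $t$ is $\mathcal F_t=\sigma(M_{\le t})$. The parts are those of the matroid, and the items are the features. Put $g_{t,j,\omega}=1$ if $M_t$ lies in part $j$ and covers $\omega$, and $0$ otherwise.

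Let $\phi_{t,\omega}(M_{<t},o)$ be the probability, given $M_{<t}$ and $o_t=o$, that $o_t$ is the first element of $O$ covering $\omega$. Put
$$p_{t,j}=\frac{\mathbf 1[M_t\in j]}{H+1},\qquad p'_{t,\omega}=\frac{\phi_{t,\omega}(M_{<t},M_t)}{H+1}\le\sum_jg_{t,j,\omega}\,p_{t,j}.$$

The set $O$ has at most one element in each part and at most one first element for each feature. By the equality of laws, each sequence $p_{\cdot,j}$ and $p'_{\cdot,\omega}$ has conditional expected sum at most $H/(H+1)$ over the steps after $t$. Its term at step $t$ is at most $1/(H+1)$.

Applying (5) to these sequences gives $z$ and $y$ satisfying (4), with $\mathrm{opt}=\frac H{H+1}\mathbb Ef(O)$.

Given a feasible $x$, choose one recorded element per part, independently, with probabilities $x_{t,j}$. This covers $\omega$ with probability at least $1-\exp(-\sum_{t,j}g_{t,j,\omega}x_{t,j})$. So the algorithm's expected value is at least $\mathrm{alg}\ge\gamma\frac H{H+1}\mathbb Ef(O)$.

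*Memory and minimax.* The expected number of records is at most $Hk$. Stop recording after $Hk/\varepsilon$ records. By Markov's inequality, this loses at most $2\varepsilon v\le2\varepsilon\,\mathbb Ef(O)$. The records and their time stamps occupy $O_\varepsilon(k\log n)$ bits.

Apply the minimax theorem to the payoff $f(S)-(\gamma-O(\varepsilon))\mathrm{OPT}$. It gives one randomized algorithm with this ratio on every stream whose optimum lies in $[v,2v)$. Run these algorithms in parallel for the $O(\log n)$ values of $v$, and return the best output. ∎

## 5. Proof of the lifting theorem

We run many copies of the game, called locations, so that all scenarios occur at once. A *generic* element covers nearby locations, which almost always have the same scenario as its own. A *planted* element covers the rare nearby locations that have other scenarios. It can therefore move coverage between scenarios, as (4) permits.

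The main difficulty is that exact oracle answers would let an algorithm index the planted elements before it needs them. We remove this information while preserving submodularity. The tree traversal and the cap on query size follow [CP22]. The hidden colors and the logarithmic cutoff adapt the symmetry-gap method of [MSV08].

Scale the game so that $\mathrm{opt}=1$, and fix a small rational $\varepsilon<1/|J|$. A parameter $N$ tends to infinity. Constants in $O(\cdot)$ may depend on the game and on $\varepsilon$. Constants in $O_*(\cdot)$ depend on the game only.

Constants $d$ and $\zeta$ are fixed below. After them we choose $m=\Theta(\log N)$, suitably divisible and with a large enough implied constant. With $g_{\max}$ the largest rate, put
$$D=m^d,\quad B=D/\varepsilon,\quad\beta=D^{-5},\quad K=D^7,\quad M=\lceil6Bg_{\max}/\varepsilon\rceil .$$

### 5.1 Locations, elements and updates

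Let $\pi$ be the law on $\mathbb Z_q$ that gives $0$ with probability $1-\varepsilon$ and is uniform otherwise. Write $\pi^L$ for its $L$-fold product. A *labeling* is a map $r=(r_1,\dots,r_L):[m]\to\mathbb Z_q^L$ that takes each value $c$ exactly $\pi^L(c)m$ times.

A *location* is a tuple $\ell\in[m]^d$, and its scenario is $\xi(\ell)=\sum_ir(\ell_i)$. We use two kinds of Markov kernel on locations. Both choose a uniform $i\in[d]$ and replace $\ell_i$ by a uniform $x$, subject to a condition:

* $P_t$ requires $r_{<t}(x)=r_{<t}(\ell_i)$.
* $P^\Delta$, for $\Delta\in\mathbb Z_q^L$, requires $r(x)=r(\ell_i)+\Delta$.

The kernel $P_t$ is symmetric, depends only on $r_{<t}$, and preserves $\xi_{<t}$. From a uniform location, it changes $\xi$ with probability at most $2L\varepsilon$.

The kernel $P^\Delta$ adds $\Delta$ to $\xi$. Its column sum is
$$\sum_\ell P^\Delta(\ell,\ell')=\frac1d\sum_i\frac{\pi^L(r(\ell_i')-\Delta)}{\pi^L(r(\ell_i'))}.$$
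For uniform $\ell'$, this is an average of bounded independent variables of mean one.

Choose $d$ so large that two properties hold. First, all but an $\varepsilon$ fraction of locations are *typical*, meaning that their column sums are at least $1-\varepsilon$ for every $\Delta$. Second, every scenario occurs at $(1\pm\varepsilon)q^{-L}D$ locations.

**The tree.** Take a tree of depth $L$ in which a node of depth $t$ has $n_t$ leaves below it. Here $n_L=1$, and each node of depth $t-1$ has $Nn_t$ children. Thus $n_0=N^{2^L-1}$.

Each node of depth $t\ge1$ independently draws $r_t$, uniformly among the maps that extend its ancestors' $r_{<t}$ with the correct frequencies. In this way every leaf $\lambda$ has a labeling $r^\lambda$.

**Vectors.** A *point* is a pair $p=(\omega,\ell')$, with weight $w_p=w_\omega$. A *type* is a triple $\tau=(\nu,j,\ell)$, where $\nu$ is an internal node, say of depth $t-1$. Its generic vector is
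$$a_\tau(\omega,\ell')=g_{t,j,\omega}(\xi_{<t}(\ell))\,P_t(\ell,\ell').$$

Let $\mu_{t,\omega}(\cdot\mid\xi_{<t})$ be the law proportional to $y_{t,\omega}$ on the scenarios extending $\xi_{<t}$. If $y_{t,\omega}$ vanishes on all of them, use the uniform law. For a leaf $\lambda$ below $\nu$, define the planted vector, using $r^\lambda$, by
$$b_{\tau,\lambda}(\omega,\ell')=g_{t,j,\omega}(\xi_{<t}(\ell))\sum_{\xi'}\mu_{t,\omega}(\xi'\mid\xi_{<t}(\ell))\,P^{\xi'-\xi(\ell)}(\ell,\ell').$$
Both vectors have entries at most $g_{\max}$ and $\ell_1$-norm $O(1)$. Also $b_{\tau,\lambda}\le(q/\varepsilon)^La_\tau$ pointwise.

**Elements.** Each type of a node $\nu$ of depth $t-1$ has $2KMn_{t-1}$ elements. Types are public. Each element $e$ independently receives a secret uniform leaf $\lambda(e)$ below $\nu$, and a secret uniform color in $[M]$. Write $a_e=a_{\tau(e)}$ and $b_e=b_{\tau(e),\lambda(e)}$.

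* The *owner* of $e$ is the child of $\nu$ on the path to $\lambda(e)$.
* A *group* consists of the elements with a given type and owner.
* A *class* consists of the elements with a given leaf and color.

**Matroid and updates.** A set is independent if it has at most $K$ elements for each pair $(j,\ell)$. The rank is $K|J|D=\log^{O(1)}N$.

Traverse the tree depth first. Insert all elements of a node's types on entering it, and delete them on leaving it. The number of updates is $n=n_0\log^{O(1)}N\le N^{2^L}$.

Let $W=\max(1,\max_\omega w_\omega)$, and let $h$ be a vector on points with entries in $[0,W]$. Call a non-root node $\sigma$ *$(h,\zeta)$-correlated* if $|\langle b_{\tau,\lambda}-a_\tau,h\rangle|>\zeta$ for some type $\tau$ of its parent and some leaf $\lambda$ below $\sigma$.

**Lemma 10.**

(a) Fix $h$ and all labels outside the subtree of $\sigma$. Then $\sigma$ is $(h,\zeta/2)$-correlated with probability at most $n^{-10}$.

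(b) With probability $1-o(1)$, for every $h$ at most $LD$ nodes are $(h,\zeta)$-correlated.

*Proof.* (a) Let $\sigma$ have depth $t$. For each leaf $\lambda$ below it and each $c$, the set $\{x:r^\lambda(x)=c\}$ is a uniform subset of size $\Omega(m)$ of $\{x:r_{<t}(x)=c_{<t}\}$.

Fix $\omega,\ell,i$, and consider the value of $h(\omega,\cdot)$ at $\ell$ with $\ell_i$ replaced by $x$. By Hoeffding's inequality for sampling without replacement, its means over the two sets differ by at most any prescribed constant, except with probability $e^{-\Omega(m)}$. Take a union bound over $\lambda,c,\omega,\ell,i$. The quantity $\langle b_{\tau,\lambda}-a_\tau,h\rangle$ is a combination of these differences with total weight $O(1)$.

(b) Given the labels of depth less than $t$, the subtrees rooted at depth $t$ are independent. So for fixed $h$, the probability that $D$ of their roots are $(h,\zeta/2)$-correlated is at most $n^{-9D}$. Take a union bound over $t$ and over a sufficiently fine sup-norm net of vectors $h$. Such a net has size $e^{O(D)}$. ∎

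Call the labels *valid* if (b) holds.

### 5.2 The objective

Fix a smooth, convex, nonincreasing, eventually constant function $\kappa$ on $[0,\infty)$ with
$$\kappa(s)=e^{-s}\ \text{ for }s\le\varepsilon,\qquad\varepsilon/2\le\kappa(s)\le(1-s)_++2\varepsilon .$$
To obtain one, keep the slope at most $-(1-2\varepsilon)$ until the value reaches $\varepsilon$, and then flatten it.

For nonnegative variables $u_\tau$ and $v_e$, put
$$h(p)=w_p\,e^{-\sum_\tau u_\tau a_\tau(p)}\prod_{\text{classes }Y}\kappa\Big(\sum_{e\in Y}v_eb_e(p)\Big),\qquad\Psi(u,v)=\sum_p\big(w_p-h(p)\big).$$
The argument of $\kappa$ is the *load* of class $Y$ at $p$.

Let $\mathbf u_e$ and $\mathbf v_e$ be the unit vectors of the coordinates $u_{\tau(e)}$ and $v_e$. We say that both have type $\tau(e)$. Put $\mathbf s_e=\mathbf v_e-\mathbf u_e$ and $\delta_e=\langle\nabla\Psi,\mathbf s_e\rangle$. Thus $\delta_e$ is the gain from switching $e$ from generic to planted. Let $H$ be the Hessian of $\Psi$. Differentiating gives three properties.

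* **(P1)** First partial derivatives of $\Psi$ are nonnegative and second ones are nonpositive. Those of orders one to three are $O(1)$.
* **(P2)** For elements $i,j$, let $Q_{ij}=-H(\mathbf u_i,\mathbf u_j)=\sum_ph(p)a_i(p)a_j(p)$. Every entry of $H$ between coordinates of types $\tau(i)$ and $\tau(j)$ has absolute value at most $C_0Q_{ij}$, for a constant $C_0\ge1$. This uses $b_e\le(q/\varepsilon)^La_e$ and $\kappa\ge\varepsilon/2$.
* **(P3)** If the class of $e$ has load at most $\varepsilon$ everywhere, then $\delta_e=\langle b_e-a_e,h\rangle$.

When $\|(u,v)\|_1\le B+1$, only $O(D)$ classes have load above $\varepsilon$ somewhere, and each class has at most $L$ owners. Each owner has $|J|D$ groups. So for valid labels, at any such $(u,v)$,
$$\text{the elements with }|\delta_e|>\zeta\text{ lie in }O(D^2)\text{ groups.}\tag{6}$$

**Cutoffs.** Let $\iota=\varepsilon^2/(24C_0)$. Choose a constant $A$ and a smooth nonincreasing function $\chi$ that equals $1$ on $[0,1]$, equals $0$ on $[A,\infty)$, and satisfies $s|\chi'(s)|\le\iota$. This is possible because $\int ds/s$ diverges. Put
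$$C_1=(A+1)\big(2\|\chi'\|_\infty+A\|\chi''\|_\infty\big).$$

Choose a smooth, concave, nondecreasing $\phi$ with $\phi(0)=0$ that is linear on $[0,1/2]$ and has $\phi''\le-1$ on $[1,A]$. Finally choose $\zeta\in(0,\varepsilon]$ with $(C_1+1)\zeta\phi'(0)\le\varepsilon$. None of these choices depends on $m$.

**Activation.** Let $x\ge0$ be a vector of element masses, with total mass $|x|$. For a group $G$, put $\chi_G=\chi(x(G)/\beta)$. First activate only the heavy groups:
$$\tilde Z=\sum_ex_e(\mathbf u_e+\tilde\theta_e\mathbf s_e),\qquad\tilde\theta_e=(1-\varepsilon)(1-\chi_{G(e)}).$$
Let $\tilde\delta_e=\delta_e(\tilde Z)$ and $\psi_e=\chi(|\tilde\delta_e|/\zeta)$. Then also activate the elements for which switching matters:
$$Z=\sum_ex_e(\mathbf u_e+\theta_e\mathbf s_e),\qquad\theta_e=(1-\varepsilon)(1-\chi_{G(e)}\psi_e).$$
An element with $x(G(e))\le\beta$ and $|\tilde\delta_e|\le\zeta$ has $\theta_e=0$, so it is exactly generic. Define $F(x)=\Psi(Z)$ and
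$$\Phi(x)=F(x)+(C_1+1)\zeta\beta\sum_G\phi\big(x(G)/\beta\big)+\varepsilon\Big(2|x|-\frac{|x|^2}{2B}\Big).$$
The objective is $f(S)=\min\{D,\Phi(\mathbf 1_S/K)\}$ for $|S|\le BK$, and $f(S)=D$ for larger sets.

**Lemma 11.** For valid labels and large $N$, the function $f$ is monotone and submodular.

*Proof.* Fix $x$ with $|x|\le B+1$, and fix elements $i,j$. Put $\eta=\beta D^2=D^{-3}$. Unmarked $H$, $Q$ and $\delta_e$ are evaluated at $Z$, and $\tilde H$ is the Hessian at $\tilde Z$. Vector errors are measured in $\ell_1$.

Call $e$ *exceptional* if $x(G(e))<A\beta$ and $|\tilde\delta_e|>\zeta$. By (6), the exceptional elements have total mass $O(\eta)$. Hence $Z-\tilde Z=O(\eta)$. By (P1), both $\delta_e-\tilde\delta_e$ and the entries of $H-\tilde H$ are $O(\eta)$. In particular, $|\delta_e-\tilde\delta_e|\le\zeta$.

Call $(i,j)$ *transitional* if $i$ and $j$ lie in one group whose mass is in $[\beta,A\beta]$. The vector $\partial_i\partial_j\tilde Z$ is $O(1/\beta)$ for transitional pairs and zero otherwise.

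*First derivatives.* Derivatives of $\psi_e$ matter only for exceptional $e$. Therefore
$$\partial_iZ=\mathbf u_i+\theta_i\mathbf s_i+\sum_{e\in G(i)}c_e\mathbf s_e+O(\eta),\qquad c_e\ge0,\quad\sum_ec_e\le\iota,\tag{7}$$
where $c_e=(1-\varepsilon)x_e\psi_e|\partial_i\chi_{G(i)}|$. Since $1-\theta_i\ge\varepsilon>\iota$, the main part of (7) is a probability vector. Thus $\partial_iF\ge-O(\eta)$. In the same way, $\partial_i\tilde Z$ is a probability vector on coordinates of type $\tau(i)$.

*Second derivatives.* We have
$$\partial_i\partial_jF=H(\partial_iZ,\partial_jZ)+\delta_i\partial_j\theta_i+\delta_j\partial_i\theta_j+\sum_ex_e\delta_e\,\partial_i\partial_j\theta_e .$$
By (7), (P1) and (P2), the first term is at most $(-\varepsilon^2+8\iota C_0)Q_{ij}+O(\eta)$. Expand the remaining terms by the product rule, and sort them by the number of derivatives that fall on $\psi$.

1. *No derivative on $\psi$.* These terms vanish unless $(i,j)$ is transitional. If $\psi_e\ne0$, then $|\delta_e|\le(A+1)\zeta$. So they total at most $C_1\zeta/\beta$.

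2. *One derivative on $\psi$.* Let $e\in G(i)$. If $\partial_j\psi_e\ne0$, then $|\tilde\delta_e|\ge\zeta$, so $|\delta_e|\le2|\tilde\delta_e|$. The bound $s|\chi'(s)|\le\iota$ gives
$$|\delta_e\partial_j\psi_e|\le2\iota\,|\tilde H(\mathbf s_e,\partial_j\tilde Z)|\le4\iota C_0Q_{ij}+O(\eta).$$
These expressions occur with coefficients of total absolute value at most $\chi_{G(i)}+x(G(i))|\partial_i\chi_{G(i)}|\le2$. The same holds with $i$ and $j$ exchanged. The total is at most $16\iota C_0Q_{ij}+O(\eta)$.

3. *Two derivatives on $\psi$.* Only exceptional $e$ contribute, each with a factor $x_e$. The derivative $\partial_i\partial_j\psi_e$ is $O(1/\beta)$ for transitional pairs and $O(1)$ otherwise. The total is $O(D^2)$ for transitional pairs and $O(\eta)$ otherwise.

By the choice of $\iota$, the multiples of $Q_{ij}$ sum to at most zero. Also $O(D^2)\le\zeta/\beta$ for large $N$. Therefore
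$$\partial_i\partial_jF\le O(\eta)+(C_1+1)(\zeta/\beta)\,\mathbf 1[(i,j)\text{ is transitional}].$$

The $\phi$ term in $\Phi$ cancels the transitional contribution. The last term in $\Phi$ has first derivatives at least $\varepsilon/2$ and second derivatives $-\varepsilon^2/D$, which absorb the $O(\eta)$ errors. So $\partial_i\Phi\ge0$ and $\partial_i\partial_j\Phi\le0$ whenever $|x|\le B+1$.

Taking the minimum with $D$ preserves monotonicity and submodularity. Since $\Phi\ge D$ for $B\le|x|\le B+1$, so does extending by the constant $D$. ∎

### 5.3 The gap at a leaf

Choose a uniformly random leaf $\lambda$, with path $\nu_0,\dots,\nu_L=\lambda$. Consider the moment when the insertions at $\nu_{L-1}$ are complete. The present elements are those whose types belong to $\nu_0,\dots,\nu_{L-1}$. Compute scenarios using $r^\lambda$.

**Lemma 12.** With probability $1-o(1)$, both statements below hold at this moment.

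(a) $\mathrm{OPT}\ge(1-O_*(\varepsilon))D$.

(b) Let $S$ be any independent set of present elements that has no element owned by $\nu_1,\dots,\nu_L$ and at most $\varepsilon K/g_{\max}$ elements of each color. Then $f(S)\le(\mathrm{alg}+O_*(\varepsilon))D$.

*Proof.* (a) By a Chernoff bound, with probability $1-o(1)$ every present type has at least $K$ elements in the class with leaf $\lambda$ and color $1$. From type $(\nu_{t-1},j,\ell)$, take $\lfloor Kz_{t,j}(\xi(\ell))\rfloor$ of them. The resulting set is independent by (4). Every group it meets has mass $\Omega(1)>A\beta$, so all chosen elements have $\theta_e=1-\varepsilon$.

Let $\ell'$ be typical, with scenario $\xi'$. Sort the source locations $\ell$ by their scenario $\xi$, and use the column sums of $P^{\xi'-\xi}$. The load of the class at $(\omega,\ell')$ is at least
$$(1-\varepsilon)^3\sum_t\mu_{t,\omega}(\xi'\mid\xi'_{<t})\sum_{\xi:\,\xi_{<t}=\xi'_{<t}}\ \sum_jg_{t,j,\omega}(\xi'_{<t})\,z_{t,j}(\xi).$$
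By (4) and the definition of $\mu$, this is at least $(1-\varepsilon)^3\sum_ty_{t,\omega}(\xi')$. Now use $1-\kappa(s)\ge\min(s,1)-2\varepsilon$ and sum over the points.

(b) Let $C_\xi$ be the set of locations with scenario $\xi$. By Lemma 10(a), with probability $1-o(1)$ no sibling of a path node is $(h,\zeta)$-correlated for any indicator $h$ of a set $\{\omega\}\times C_\xi$.

The color condition keeps all loads at most $\varepsilon$. So for $x=\mathbf 1_S/K$,
$$F(x)=\sum_pw_p(1-e^{-\Lambda(p)}),\qquad\Lambda=\sum_ex_e\big(a_e+\theta_e(b_e-a_e)\big).$$
Bound this from above by Jensen's inequality on each set $\{\omega\}\times C_\xi$. The function $1-e^{-s}$ is $1$-Lipschitz for $s\ge0$, and $|x|\le|J|D$. So dropping the terms $b_e-a_e$ changes the bound by $O_*(\zeta)D$. Dropping the transitions of $P_t$ that change the scenario costs another $O_*(\varepsilon)D$.

The remaining average exponent on $\{\omega\}\times C_\xi$ is at most $\sum_{t,j}g_{t,j,\omega}(\xi_{<t})\,\bar x_{t,j}(\xi)$. Here $\bar x_{t,j}(\xi)$ is the mass of type $(\nu_{t-1},j,\ell)$, averaged over $\ell\in C_\xi$. Independence of $S$ gives $\sum_t\bar x_{t,j}(\xi)\le1$, so $\bar x(\xi)$ is feasible in the game.

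Hence $F(x)\le(\mathrm{alg}+O_*(\varepsilon))D$. The other terms of $\Phi$ add at most $3\varepsilon|J|D$. ∎

### 5.4 The algorithm cannot find the planted elements

Suppose an algorithm makes at most $nN^{1/4}$ queries in expectation. Cut it off after $nN^{1/2}$ queries, after which it outputs the empty set. On a valid instance this changes its behavior with probability $o(1)$. Fix its coins.

Count its output at the moment considered in §5.3 as one more query. Regard the leaf $\nu_L$ as entered just before that output. With probability $1-o(1)$ over $\lambda$, the following hold for every $t\in[L]$.

* **(i)** At least $Nn_t/\log N$ siblings come after $\nu_t$.
* **(ii)** At most $n_tN^{2/3}$ queries are made while the traversal is in the subtree of $\nu_t$.

For (ii), the average over nodes of depth $t$ is at most $1+nN^{1/2}n_t/n_0=n_tN^{1/2}\log^{O(1)}N$, and Markov's inequality applies.

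**An auxiliary run.** Fix $\lambda$ satisfying (i). Call an element *late* if its owner is some $\nu_t$ or a later sibling of some $\nu_t$. Define an oracle $f^*$ by making three changes to $f$:

* Set $\theta_e=\tilde\theta_e=0$ for late elements.
* Replace $\phi(s)$ by $\phi'(0)s$ for their groups.
* Replace $\kappa(s)$ by $e^{-s}$.

Run the algorithm against $f^*$ up to the output. Given the set of late elements, this run is independent of their owners and of all colors. Moreover, until the owner of a late element is entered, the run uses no labels from that owner's subtree.

Queries with $|S|>BK$ get the same answer from both oracles. Call any other query $S$ of the auxiliary run *bad* if one of the following holds.

1. Some color occurs more than $\varepsilon K/g_{\max}$ times in $S$.
2. Some late group has more than $\beta K/2$ elements in $S$.
3. A late element of $S$ has an owner that has not been entered and is $(h^*,\zeta)$-correlated. Here $h^*$ is the vector $h$ at $\tilde Z$ in the evaluation of $f^*(S)$.
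4. $S$ contains an element owned by some $\nu_t$ that has been entered.

If $S$ is not bad, then $f(S)=f^*(S)$. Excluding event 1 makes $\kappa$ exponential at all relevant arguments. Excluding event 2 makes the two points $\tilde Z$, and the $\phi$ terms, agree. Excluding events 3 and 4 gives, by (P3), $\theta_e=0$ for every late $e\in S$.

**Bad queries are unlikely.** The auxiliary run has at most $n^2$ queries. For each of them:

* Event 1 has probability at most $M2^{-\Omega(K)}=n^{-\omega(1)}$, by the choice of $M$.
* Event 2 has probability at most $n\big(2eB\log N/(\beta N)\big)^{\beta K/2}=n^{-\omega(1)}$, by (i).
* Event 3 has probability at most $n^{-9}$, by Lemma 10(a) and a union bound over owners.

For event 4, consider the first $n_tN^{2/3}$ queries after $\nu_t$ is entered. By (i), the probability that one of them has size at most $BK$ and contains an element owned by $\nu_t$ is at most
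$$n_tN^{2/3}\cdot BK\cdot\frac{\log N}{Nn_t}=o(1).$$

If none of these events occurs and (ii) holds in the real run, induction on the queries shows that the two runs coincide and contain no bad query. This happens with probability $1-o(1)$. In particular, the output satisfies the hypotheses of Lemma 12(b).

**Conclusion.** With probability $1-o(1)$, the labels are valid and the output has ratio at most
$$\frac{\mathrm{alg}+O_*(\varepsilon)}{1-O_*(\varepsilon)}<\gamma,$$
provided $\varepsilon$ is small enough. By averaging, there are a fixed valid instance and a fixed time at which the algorithm fails with probability $1-o(1)$ over its own coins. Since $n\le N^{2^L}$, we may take $c=2^{-L-2}$. This proves Theorem 7, and with it Theorem 2. ∎

## References

* [BBG+24] K. Banihashem, L. Biabani, S. Goudarzi, M. Hajiaghayi, P. Jabbarzade, M. Monemizadeh. Dynamic algorithms for matroid submodular maximization. SODA 2024.
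* [BGH+26] K. Banihashem, S. Goudarzi, M. Hajiaghayi, P. Jabbarzade, M. Monemizadeh. From linear to polylogarithmic: dynamic submodular maximization over matroids. arXiv:2610.35131.
* [CHJ+17] T.-H. H. Chan, Z. Huang, S. H.-C. Jiang, N. Kang, Z. G. Tang. Online submodular maximization with free disposal. SODA 2017.
* [CLS+19] D. Chakrabarty, Y. T. Lee, A. Sidford, S. Singla, S. C. Wong. Faster matroid intersection. FOCS 2019.
* [CP22] X. Chen, B. Peng. On the complexity of dynamic submodular maximization. STOC 2022; arXiv:2111.03198.
* [CVZ10] C. Chekuri, J. Vondrák, R. Zenklusen. Dependent randomized rounding via exchange properties of combinatorial structures. FOCS 2010.
* [DFL+23] P. Dütting, F. Fusco, S. Lattanzi, A. Norouzi-Fard, M. Zadimoghaddam. Fully dynamic submodular maximization over matroids. ICML 2023.
* [FLN+22] M. Feldman, P. Liu, A. Norouzi-Fard, O. Svensson, R. Zenklusen. Streaming submodular maximization under matroid constraints. ICALP 2022; arXiv:2107.07183.
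* [FNSZ20] M. Feldman, A. Norouzi-Fard, O. Svensson, R. Zenklusen. The one-way communication complexity of submodular maximization with applications to streaming and robustness. STOC 2020.
* [Gri99] G. Grimmett. *Percolation*, second edition. Springer, 1999.
* [HMM26] M. Hajiaghayi, D. Mittal, M. Monemizadeh. Near-optimal streaming submodular maximization over matroids. arXiv:2612.11684.
* [KT24] Y. Kobayashi, T. Terao. Subquadratic submodular maximization with a general matroid constraint. ICALP 2024.
* [LMN+20] S. Lattanzi, S. Mitrović, A. Norouzi-Fard, J. Tarnawski, M. Zadimoghaddam. Fully dynamic algorithm for constrained submodular optimization. NeurIPS 2020.
* [Mon20] M. Monemizadeh. Dynamic submodular maximization. NeurIPS 2020.
* [MSV08] V. Mirrokni, M. Schapira, J. Vondrák. Tight information-theoretic lower bounds for welfare maximization in combinatorial auctions. EC 2008.
* [Ngu19] H. L. Nguyễn. A note on Cunningham's algorithm for matroid intersection. Preprint, 2019.
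* [Ter26] T. Terao. Nearly-linear query algorithm for submodular maximization subject to a matroid constraint. arXiv:2611.05021.
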